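# Compactness of isospectral domains in three-dimensional space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Dirichlet isospectral family of smooth bounded domains in $\mathbb R^3$ with connected boundary is precompact in the $C^\infty$ topology. No convexity, curvature bound or genus bound is assumed. For disconnected boundaries, the only possible obstruction is a spherical boundary component shrinking to a point. The proof rests on an insertion inequality for the heat trace and a heat expansion, through the constant term, for surfaces whose curvature is only square integrable.

## 1. Introduction

Melrose [14] proved that isospectral plane domains have uniformly $C^\infty$-bounded boundary curvature. Osgood, Phillips and Sarnak proved $C^\infty$ compactness for isospectral closed surfaces [16] and plane domains [17]. Kim [9] extended the latter theorem to flat orientable bordered surfaces of negative Euler characteristic. There are planar analogues for exterior domains (Hassell–Zelditch [7]) and for the Steklov problem (Jin–Wang [8]).

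For closed three-manifolds, compactness was known in a conformal class [4, 5] and under a lower bound on the lengths of closed geodesics [1]. Li, Wu and Zhou [13] recently removed that hypothesis. These theorems do not apply to domains: the double of a domain generally has only a Lipschitz metric, and its spectrum involves the Neumann eigenvalues. To my knowledge, no compactness theorem was known for Euclidean domains of dimension greater than two, even for convex ones.

Call a family of smooth bounded domains in $\mathbb R^3$ **precompact** if every sequence in it has, after translations, a subsequence $\Omega_i$ with the following property. There are a compact manifold with boundary $M$ and diffeomorphisms $F_i:M\to\overline{\Omega_i}$ converging in $C^\infty(M,\mathbb R^3)$ to an immersion that is injective on the interior of $M$.

The flat metrics then converge smoothly up to the boundary, as in [9, 17]. If the family is isospectral, the limit has the same spectrum by the min-max principle.

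**Theorem 1.** *Every Dirichlet isospectral family of smooth bounded domains in $\mathbb R^3$ with connected boundary is precompact. It contains only finitely many ambient isotopy classes.*

Boundary area is a spectral invariant, so Theorem 1 is a case of the following.

**Theorem 2.** *A Dirichlet isospectral family of smooth bounded domains in $\mathbb R^3$ is precompact if and only if the boundary components diffeomorphic to $S^2$ have area bounded away from zero. In that case it contains only finitely many ambient isotopy classes.*

Necessity is immediate. I do not decide whether the condition in Theorem 2 can fail.

**Method.** The exclusion of thin parts parallels the insertion argument in Kim's paper [9], which goes back to Osgood, Phillips and Sarnak. One compares the heat trace of a degenerating object with a sum of contributions from pieces. The discrepancy has a sign, and thin parts force a spectral quantity to diverge.

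Here the pieces are the sheets of a weak limit of the boundaries, and the constant heat coefficient $a_3$ replaces the determinant. We show that thin interior parts make the discrepancy infinite, and that otherwise it vanishes. The weak limit therefore has the same $a_3$. Since $a_3$ is essentially the Willmore energy, no curvature concentrates, and the higher heat invariants give smooth bounds. The main difficulty, treated in §§4–5, is that the weak limit is only $W^{2,2}$ and need not be locally a graph.

**Notation.** On $\Sigma=\partial\Omega$, let $\nu$ be the outward normal, $A=d\nu$, $H=\operatorname{tr}A$ and $K=\det A$. The area measure is $d\sigma$. We write $x=(x',x_3)$, and $B_r\subset\mathbb R^3$, $D_r\subset\mathbb R^2$ for balls about the origin.

## 2. Heat invariants

The Dirichlet heat trace has an expansion $Z(t)\sim\sum_{n\ge0}a_nt^{(n-3)/2}$, where [2]

$$
a_0=\frac{|\Omega|}{(4\pi)^{3/2}},\quad a_1=-\frac{|\Sigma|}{16\pi},\quad a_2=\frac{\int_\Sigma H}{3(4\pi)^{3/2}},\quad a_3=\int_\Sigma Q(A),\quad Q(A)=\frac{3|A|^2-14K}{1536\pi}.\tag{2.1}
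$$

By Gauss–Bonnet,

$$
1536\pi\,a_3=3\int_\Sigma|A|^2-28\pi\chi(\Sigma).\tag{2.2}
$$

On any compact flat three-manifold, $a_n$ for $n\geq 2$ is the boundary integral of a universal combination of complete contractions of

$$
\nabla^{j_1}A\otimes\dots\otimes\nabla^{j_q}A,\qquad \sum(j_l+1)=n-1.
$$

We also use Melrose's theorem [14]. For a plane domain with boundary curvature $\kappa$, the coefficient of $t^{m+1/2}$ is a nonzero multiple of $\int(\kappa^{(m)})^2$, plus terms of higher degree in $\kappa$.

**Lemma 3.** *For $m\ge1$, $a_{2m+3}$ equals $\alpha_m\int|\nabla^mA|^2$ plus terms with $q\ge4$ factors, where $\alpha_m\ne0$.*

*Proof.* A complete contraction has an even number of indices, so $q$ is even. Work modulo terms with $q\ge4$. By the Gauss and Codazzi equations, each $\nabla^jA$ is then totally symmetric.

After integration by parts, a quadratic term is a contraction of two copies of $\nabla^mA$. If one copy contains a trace, so does the other. The term then has the form $\int\nabla_aT_{aI}\nabla_bT_{bI}$, with $T$ a contraction of $\nabla^{m-1}A$. Two integrations by parts give $\int\nabla_bT_{aI}\nabla_aT_{bI}$, which has fewer traces. Thus every quadratic term reduces to a multiple of $\int|\nabla^mA|^2$.

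Apply the formula to the product of a plane domain and a circle. Melrose's theorem gives $\alpha_m\neq0$. ∎

Fix an isospectral sequence $\Omega_i$ satisfying the condition of Theorem 2, and put $\Sigma_i=\partial\Omega_i$. The number of spherical components is bounded, so $\chi(\Sigma_i)$ is bounded above. By (2.2),

$$
\int_{\Sigma_i}|A|^2\le C.
$$

Each component contributes at least $8\pi$ to this integral, and $|K|\le|A|^2/2$. Hence the number and genera of the components are bounded.

For a closed connected surface with $W=\frac14\int H^2$, Simon's inequalities [18] state that

$$
(\text{area}/W)^{1/2}\le\operatorname{diam}\le C(\text{area}\cdot W)^{1/2}.\tag{2.3}
$$

After translations, all $\Omega_i$ therefore lie in one ball. Passing to a subsequence, we assume that $1_{\Omega_i}\to1_\Omega$ almost everywhere for a set $\Omega$ of finite perimeter. We also assume that the measures $|A|^2d\sigma$ on $\Sigma_i$ converge weakly to a measure $\mu$ on $\mathbb R^3$.

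## 3. A weak limit of the boundaries

A **weak immersion** is a map $f\in W^{2,2}(S,\mathbb R^3)$ of a closed, possibly disconnected, Riemann surface whose induced metric in holomorphic charts is $e^{2u}|dz|^2$, with $u$ locally bounded. Define $a_1(f),a_2(f),a_3(f)$ by (2.1). Gauss–Bonnet and the first variation formula hold for weak immersions [10, §2], and therefore so does (2.2).

**Proposition 4.** *After passing to a subsequence, there are a weak immersion $f:S\to\mathbb R^3$, finite sets $P\subset S$ and $Y\supset f(P)$ in $\mathbb R^3$, and orientation-preserving embeddings $f_i$ into $\Sigma_i$ of the members of an exhaustion of $S\setminus P$, such that:*

*(a) On compact subsets of $S\setminus P$, $f_i\rightharpoonup f$ in $W^{2,2}$ and the induced metrics are uniformly equivalent to a fixed metric.*

*(b) $|\Sigma_i|\to\operatorname{area}(f)$, and all limit points of the $\Sigma_i$ lie in $f(S)\cup Y$.*

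*Proof.* If branch points in $P$ are allowed, this is the bubble-tree theorem of Chen and Li [6, Theorem 1 and properties 1)–3) following it], applied to each component. Its hypotheses are fixed genus and bounded area and Willmore energy. The metric equivalence in (a) is the noncollapsing alternative of Hélein's theorem [10, Theorem 5.1 and Corollary 5.2], once $P$ includes the curvature concentration points.

We take for $S$ the disjoint union of the closed Riemann surfaces making up the limits. If a component converges to a point, we put that point in $Y$. Its area tends to zero by (2.3).

It remains to exclude branching. By [10, Theorem 3.1 and its proof], each $p\in P$ has an integer multiplicity $d\ge1$, and $f$ is a weak immersion near $p$ if $d=1$. Moreover, suitable rescalings of $f$ at $p$ converge uniformly on $\{1/2\le|z|\le2\}$ to $(z^d,0)$, up to a similarity.

Some rescaled embedding $f_i$ is therefore within $1/10$ of $(z^d,0)$ on this annulus. Take a round vertical cylinder of radius close to $1$, transverse to $f_i$. Its preimage contains a simple closed curve separating the two boundary circles. The image of this curve is a simple closed curve on the cylinder with winding number $\pm d$. Hence $d=1$. ∎

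In (a), the normals and area elements converge boundedly almost everywhere along a subsequence, and the second fundamental forms converge weakly in $L^2$. By (b), the part of $\Sigma_i$ outside the image of a large compact subset of $S\setminus P$ has small area. By Cauchy–Schwarz, it also has small $\int|H|$. Consequently

$$
a_1(f)=a_1,\qquad a_2(f)=a_2,\qquad D1_\Omega=-f_*(\nu\,d\sigma),\qquad \mu\ge f_*(|A|^2d\sigma).\tag{3.1}
$$

For large $i$ we also have

$$
\chi(\Sigma_i)\le\chi(S).\tag{3.2}
$$

To see this, let $S'$ be $S$ with small open discs about the points of $P$ removed. The closure of $\Sigma_i\setminus f_i(S')$ has $|P|$ boundary circles. Each of its components with boundary has $\chi\le1$. Its closed components collapse to points, so they are not spheres and have $\chi\le0$. Thus $\chi(\Sigma_i)\le\chi(S')+|P|=\chi(S)$.

## 4. A randomly rotated set near a graph

Let $\Gamma\subset\overline{B_1}$ be compact and connected, with $0\in\Gamma$. Let $R$ be a uniformly distributed rotation. All bounds in this section are independent of $\Gamma$.

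Fix a smooth radial function $\zeta\ge0$ supported in $\{2<|x|<3\}$, with $2\pi\int\zeta(r)r\,dr=1$. Its integral over every plane at distance at most $2$ from the origin equals $1$. For an open set $U$ with rectifiable boundary $T$, put

$$
m(x)=\int_T\zeta(x-y)\,d\sigma(y),\qquad
\Psi(U)=\int\frac{\zeta(x)}{m(x)}\,\mathbb P\bigl(x\in U,\ x+R\Gamma\not\subset U\bigr)\,dx .
$$

This depends only on $U\cap B_6$. We use it only when $T$ is close to a plane through $0$, in which case $m$ is close to $1$ wherever the integrand is nonzero.

Write $\|h\|$ for the $W^{1,4}(D_{10})$ norm, and set $\psi(h)=\Psi(\{x_3<h(x')\})$.

**Lemma 5.** *For small $\|h\|$,*

$$
\psi(h)=c_1+\int h\,\Delta g\,dw+\mathcal R(h).
$$

*Here $0\le c_1\le1$, and $g$ is a smooth radial function supported in $D_6$ with uniformly bounded derivatives of each order. The remainder is invariant under rotations of $\mathbb R^2$ and satisfies*

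$$
\mathcal R(0)=0,\qquad|\mathcal R(h)-\mathcal R(\tilde h)|\le C(\|h\|+\|\tilde h\|)\|h-\tilde h\|.\tag{4.1}
$$

*Proof.* The set $(w,x_3)+R\Gamma$ lies below the graph exactly when $x_3<d_h(w)$, where

$$
d_h(w)=\min_{y\in R\Gamma}\bigl(h(w+y')-y_3\bigr).
$$

With $W_h=\zeta/m$, we therefore have

$$
\psi(h)=\mathbb E\int_{D_3}\int_{d_h(w)}^{h(w)}W_h(w,x_3)\,dx_3\,dw .
$$

For almost every $R$, the set $R\Gamma$ has a unique highest point $y_*$. Put

$$
\ell_h(w)=h(w+y_*')-y_{*3},\qquad e_h=\ell_h-d_h .
$$

Then $\ell_h$ is affine in $h$, while $e_h$ is nonnegative and convex in $h$.

*Step 1: for every $h$, small or not,*

$$
\mathbb E\int_{D_3}e_h\le C\|h\|^2.\tag{4.2}
$$

For $w\in D_4$, let $\lambda(w)=\sup_{0<|v|\le2}|h(w+v)-h(w)|/|v|$. Morrey's inequality bounds $\lambda^3$ by a constant times the maximal function of $|\nabla h|^3$. Hence $\|\lambda\|_{L^4}\le C\|h\|$. Moreover,

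$$
e_h(w)\le\omega_R\bigl(\lambda(w+y_*')\bigr),\qquad
\omega_R(l):=\max_{y\in R\Gamma}\bigl(l|y-y_*|+y_3-y_{*3}\bigr).
$$

Translating $w$ gives $\int_{D_3}e_h\le\int_{D_4}\omega_R(\lambda(w))\,dw$. It thus suffices to prove $\mathbb E\,\omega_R(l)\le Cl^2$. Since $\omega_R(l)\le2l$, we may assume $l<1/10$.

Let $s(v)=\max_{y\in\Gamma}y\cdot v$ and $\theta=R^{-1}\mathbf e_3$. Then

$$
\omega_R(l)=\max_{|v|\le l}\bigl(s(\theta+v)-s(\theta)-v\cdot R^{-1}y_*\bigr).
$$

The expression being maximized is nonnegative and convex in $v$. The ball $|v|\le l$ lies in the convex hull of the six points $\pm2l\mathbf e_j$. Therefore

$$
\omega_R(l)\le\sum_{j=1}^3\bigl(s(\theta+2l\mathbf e_j)+s(\theta-2l\mathbf e_j)-2s(\theta)\bigr).
$$

Use the homogeneity of $s$ and substitute $\theta'=(\theta+v)/|\theta+v|$. This gives

$$
\int_{S^2}s(\theta+v)\,d\theta=\int_{S^2}s(\theta')J(v,\theta')\,d\theta'
$$

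with a fixed function $J$ that is smooth for $|v|<1$. Since $|s|\le1$ on $S^2$, the averaged second differences are $O(l^2)$. This proves (4.2).

*Step 2: the Lipschitz estimate.* Put $\tau=\|h-\tilde h\|/(\|h\|+\|\tilde h\|)\le1$. Convexity and nonnegativity give

$$
e_h-e_{\tilde h}\le\tau\,e_{\tilde h+(h-\tilde h)/\tau}.
$$

By (4.2) and symmetry,

$$
\mathbb E\int_{D_3}|e_h-e_{\tilde h}|\le C(\|h\|+\|\tilde h\|)\|h-\tilde h\|.\tag{4.3}
$$

*Step 3: the linear term.* Write $\psi=\psi_1+\psi_2$, where

$$
\psi_1=\mathbb E\int_{D_3}\int_{\ell_h}^{h}W_h\,dx_3\,dw,\qquad
\psi_2=\mathbb E\int_{D_3}e_h\int_0^1W_h(w,\ell_h-re_h)\,dr\,dw .
$$

For a graph,

$$
m(x)=\int\zeta\bigl(x-(w,h(w))\bigr)\sqrt{1+|\nabla h|^2}\,dw .
$$

So $h\mapsto W_h$ is $C^{1,1}$ near $0$, with values in $C^2(\{|x_3|\le3/2\})$. By (4.2) and (4.3), $\psi_2$ satisfies (4.1). The functional $\psi_1$ is $C^{1,1}$, so its first-order Taylor remainder satisfies (4.1) too. Its derivative at $0$ is

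$$
h\mapsto\mathbb E\int_{D_3}\Bigl[\zeta(w,0)h(w)-\zeta(w,-y_{*3})h(w+y_*')-\int_{-y_{*3}}^0\zeta\,\dot m\,dx_3\Bigr]dw,
$$

where $\dot m(x)=-\int\partial_3\zeta(x'-v,x_3)h(v)\,dv$.

This derivative has the form $\int bh$, where $b$ is smooth and supported in $D_6$, with uniformly bounded derivatives. Rotation invariance makes $b$ radial. For constant $h$ we have $m=1$ on the relevant slab and $\psi(h)=\mathbb Ey_{*3}=:c_1$. Hence $\int b=0$. The Newton potential $g$ of $b$ is therefore radial and supported in $D_6$, and $\Delta g=b$. ∎

We also write $g$ for the radial function on $\mathbb R^3$ with the same profile.

## 5. The heat expansion of a weak immersion

In this section $f:S\to\mathbb R^3$ is any weak immersion. Constants may depend on $f$.

### 5.1 Sheets

Fix a finite holomorphic atlas. Assign measurably to each $p$ a chart in which it stays a fixed distance from the edge. For a large fixed $L$, put

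$$
\eta=\eta(p,\varepsilon)=\|D^2f\|_{L^2(|z-p|<L\varepsilon)}.
$$

As $\varepsilon\to0$,

$$
\sup_p\eta\to0,\qquad \eta^2/\varepsilon^2\ \text{converges in }L^1(S).\tag{5.1}
$$

Let $F(z)=\varepsilon^{-1}(f(p+\varepsilon z)-f(p))$ on $D_L$, and let $\Lambda$ be the mean of $DF$. The Poincaré and Sobolev inequalities give

$$
\|F-\Lambda z\|_{W^{2,2}}+\|F-\Lambda z\|_{W^{1,12}}\le C\eta.\tag{5.2}
$$

Since $DF$ is conformal with factor bounded above and below, $\Lambda$ is uniformly bounded and nondegenerate for small $\varepsilon$. Applying (5.2) at all small scales shows that $f$ is bilipschitz on discs of a fixed radius.

Choose a small fixed $r_0$. The **sheet** $S_p$ is the image of the component of $f^{-1}(B(f(p),r_0))$ containing $p$. It is a properly embedded connected surface in that ball. By the Jordan–Brouwer theorem, it divides the ball into two open sides and is the relative boundary of each.

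By (5.2), the sheet is close to an oriented plane at each of its points and all small scales. A segment crossing that plane in the positive normal direction has intersection number one with the sheet, by homotopy to the affine map. Thus its endpoints lie on different sides, and the negative side is consistently defined. We call it the **inner side** $U_p$. Both sides have density $1/2$ at every point of $S_p$, and $D1_{U_p}=-\nu\,d\sigma|_{S_p}$ in the ball.

Put

$$
T=\varepsilon^{-1}(S_p-f(p)),\qquad U=\varepsilon^{-1}(U_p-f(p)),\qquad q_A(w)=-\tfrac12A(w,w).
$$

**Lemma 6.** *For small $\varepsilon$ there is $h=h_{p,\varepsilon}$ with $\|h\|\le C\eta$ such that, uniformly in $p$ and $\Gamma$,*

$$
\Psi(U)=c_1-\int_TgH\,d\sigma+\mathcal R(h)+O(\eta^3),\qquad
\int_Tg\,d\sigma=\int_{\mathbb R^2}g+O(\eta^2).\tag{5.3}
$$

*For almost every $p$, $\|h_{p,\varepsilon}/\varepsilon-q_{A(p)}\|\to0$ in a suitable orthonormal frame.*

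*Proof.* Rotate space and change the parameter linearly, preserving orientation, so that $F(w)=(w,0)+u(w)$ with $u$ bounded as in (5.2). If $L$ is large, $F$ is defined on $D_{20}$ and $T\cap B_8\subset F(D_{10})$.

Lipschitz truncation by the maximal function of $Du$ gives a $\frac1{10}$-Lipschitz map $\tilde u$ equal to $u$ outside a set of measure $O(\eta^{12})$. Every point is within $O(\eta^6)$ of the coincidence set, and $u$ is uniformly Lipschitz. Hence

$$
\|u-\tilde u\|_{L^\infty}+\|u-\tilde u\|_{W^{1,4}}\le C\eta^3.
$$

The map $(w,0)+\tilde u(w)$ parametrizes the graph of

$$
h=\tilde u_3\circ(\mathrm{id}+\tilde u')^{-1},
$$

and $\|h\|\le C\eta$. Inside $B_7$, this graph and $T$ differ by area $O(\eta^{12})$, and $U$ lies between the subgraphs of $h\pm C\eta^3$. It follows that

$$
\Psi(U)=\psi(h)+O(\eta^3).
$$

Since $g$ is even in $x_3$, the second formula in (5.3) follows as well.

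Apply the first variation formula to the field $g\mathbf e_3$:

$$
\begin{aligned}
\int_TgH\nu_3&=\int_T\langle\nabla^Tx_3,\nabla^Tg\rangle\\
&=\int\frac{\nabla h\cdot\nabla[g(w,h(w))]}{\sqrt{1+|\nabla h|^2}}\,dw+O(\eta^3)
=-\int h\,\Delta g+O(\eta^3).
\end{aligned}
$$

On $T\cap B_6$ we have $\|H\|_{L^2}\le C\eta$ and $\|1-\nu_3\|_{L^2}\le C\eta^2$. We may therefore replace $\nu_3$ by $1$. Lemma 5 now gives the first formula in (5.3).

Finally, let $p$ be an $L^2$ Lebesgue point of $Df$ and $D^2f$. Then $\eta=O(\varepsilon)$, $\Lambda\to Df(p)$, and

$$
\varepsilon^{-1}(F-\Lambda z)\to\tfrac12D^2f(p)(z,z)\quad\text{in }W^{2,2}.
$$

Choosing convergent rotations, we obtain $\tilde u_3/\varepsilon\to q_{A(p)}$ in $W^{1,4}$. The maps $\mathrm{id}+\tilde u'$ are uniformly bilipschitz, and they and their inverses tend to the identity in $W^{1,4}$. Hence $h/\varepsilon\to q_{A(p)}$. ∎

Define

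$$
I(\Gamma,\varepsilon)=\varepsilon\int_S\Psi\bigl(\varepsilon^{-1}(U_p-f(p))\bigr)\,d\sigma(p),\qquad
G_{\Gamma,\varepsilon}(A)=\varepsilon^{-2}\vartheta(\varepsilon|A|)\,\mathcal R(\varepsilon q_A).
$$

Here $\vartheta$ is a fixed cutoff with small support, equal to $1$ near $0$. The functions $G=G_{\Gamma,\varepsilon}$ do not depend on $f$. They are rotation invariant and satisfy

$$
G(0)=0,\qquad|G(A)-G(\tilde A)|\le C(|A|+|\tilde A|)|A-\tilde A|.\tag{5.4}
$$

**Lemma 7.** *Put $c_2=-\int_{\mathbb R^2}g$. Uniformly in $\Gamma$,*

$$
I(\Gamma,\varepsilon)=c_1\varepsilon\operatorname{area}(f)+c_2\varepsilon^2\int_SH+\varepsilon^3\int_SG_{\Gamma,\varepsilon}(A)+o(\varepsilon^3).
$$

*Proof.* Integrate (5.3) over $p$. By (5.1), $\int\eta^3=o(\varepsilon^2)$.

The term containing $gH$ is a double integral over nearby points of $S$, with the symmetric kernel $g((f(p)-f(p'))/\varepsilon)$. By Fubini and the second formula in (5.3), it equals

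$$
\varepsilon\int_SH\,\bigl(c_2+O(\eta^2)\bigr)\,d\sigma .
$$

Its error is at most $C\varepsilon\|H\|_2\|\eta\|_\infty\|\eta\|_2=o(\varepsilon^2)$.

By (4.1) and Lemma 6, $\varepsilon^{-2}\mathcal R(h_{p,\varepsilon})-G_{\Gamma,\varepsilon}(A(p))$ tends to zero for almost every $p$, uniformly in $\Gamma$. It is bounded by $C(\eta^2/\varepsilon^2+|A|^2)$, which is uniformly integrable by (5.1). Vitali's theorem completes the proof. ∎

### 5.2 Brownian loops

Let $\beta$ be the Brownian bridge in $\mathbb R^3$ from $0$ to $0$ in time $1$, for the generator $\sum\partial_j^2$. Put $\rho=\max|\beta|$. Let $\mathcal L_t$ be the measure $(4\pi t)^{-3/2}dx\,d\mathbb P$ on loops $\gamma=x+\sqrt t\,\beta$.

Fix a sufficiently small $\varepsilon_0>0$, depending on $f$. **All integrals against $\mathcal L_t$ are restricted to loops of size $\varepsilon:=\rho\sqrt t<\varepsilon_0$.** Since $\rho$ has Gaussian tails, the Feynman–Kac formula for a smooth bounded domain $V$ gives

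$$
Z_V(t)=\frac{|V|}{(4\pi t)^{3/2}}-\int X_V\,d\mathcal L_t+O(t^\infty),\qquad
X_V(\gamma)=1\{x\in V,\ \gamma\not\subset V\}.\tag{5.5}
$$

The error bound depends only on $|V|$ and $\varepsilon_0$.

For a weak immersion, define

$$
N(\gamma)=\int_S\frac{\zeta((x-f(p))/\varepsilon)}{\int_{S_p}\zeta((x-y)/\varepsilon)\,d\sigma(y)}\;1\{x\in U_p,\ \gamma\not\subset U_p\}\,d\sigma(p).
$$

This function counts sheets. Indeed, every $a\in\mathbb R^3$ has finitely many preimages $p_1,\dots,p_k$. In a sufficiently small ball $B$ about $a$, which we call **adapted**, the immersion consists of the sheets $S_j=S_{p_j}$, with inner sides $U_j$. The weights above integrate to $1$ on each sheet met by $\gamma$. Thus, for sufficiently small loops based in $\frac12B$,

$$
N(\gamma)=\#\{j:\ x\in U_j,\ \gamma\not\subset U_j\}.\tag{5.6}
$$

**Proposition 8.** *For every weak immersion, as $t\to0$,*

$$
\int N\,d\mathcal L_t=-\frac{a_1(f)}t-\frac{a_2(f)}{\sqrt t}-a_3(f)+o(1).
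$$

*Proof.* Let $\Gamma=\rho^{-1}\beta([0,1])$. By rotation invariance of the bridge and Fubini,

$$
\int N\,d\mathcal L_t=(4\pi t)^{-3/2}\,\mathbb E\bigl[I(\Gamma,\rho\sqrt t);\ \rho\sqrt t<\varepsilon_0\bigr].
$$

Lemma 7 and dominated convergence give

$$
\int N\,d\mathcal L_t=\frac{\bar c_1\operatorname{area}(f)}t+\frac{\bar c_2}{\sqrt t}\int H+\int G_t(A)+o(1).\tag{5.7}
$$

Here $\bar c_1,\bar c_2$ are universal constants, and

$$
G_t=(4\pi)^{-3/2}\,\mathbb E\bigl[\rho^3G_{\Gamma,\rho\sqrt t}\bigr]
$$

is independent of $f$ and satisfies (5.4). By Arzelà–Ascoli, every sequence $t\to0$ has a subsequence along which $G_t$ converges locally uniformly to some $G$.

If $f$ is the boundary of a smooth domain $V$, then $N=X_V$ on small loops. Comparing (5.5) and (5.7) with (2.1) identifies $\bar c_1$ and $\bar c_2$ as required. It also shows that $\Theta=G+Q$ satisfies

$$
\int_{\partial V}\Theta(A)=0\quad\text{for every smooth bounded domain }V.
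$$

We show that $\Theta=0$ by the usual null-Lagrangian argument. Regard $\Theta$ as a continuous symmetric function of the principal curvatures. Given $A=\operatorname{diag}(\kappa_1,\kappa_2)$, choose $\partial V$ containing the graph of $q_A$ near $0$. Perturb this graph by $\delta^2\varphi(w/\delta)$, with $\varphi\in C_c^\infty(\mathbb R^2)$. Subtracting the two integrals, dividing by $\delta^2$ and letting $\delta\to0$ gives

$$
\int\bigl[\Theta(A-D^2\varphi)-\Theta(A)\bigr]dw=0.
$$

Take $\varphi$ to be $\phi(w_1)$ times a cutoff in $w_2$ with an increasingly long plateau. We obtain

$$
\int\bigl[\Theta(\kappa_1-\phi'',\kappa_2)-\Theta(\kappa_1,\kappa_2)\bigr]dw_1=0\qquad(\phi\in C_c^\infty(\mathbb R)).
$$

By approximation, $\phi''$ may be any compactly supported even step function of mean zero. Hence $\Theta$ is affine in $\kappa_1$, and by symmetry also in $\kappa_2$. It is therefore a linear combination of $1$, $H$ and $K$. Testing on spheres of all radii gives $\Theta=0$.

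Thus $G_t\to-Q$. Since $|G_t(A)|\le C|A|^2$, dominated convergence in (5.7) finishes the proof. ∎

## 6. The insertion inequality

Return to the limit $f$ of Proposition 4. In an adapted ball about $a$, (3.1) shows that $1_\Omega-\sum_j1_{U_j}$ has zero gradient. Hence there is an integer $n(a)$ such that

$$
1_\Omega=\sum_j1_{U_j}-n(a)\quad\text{almost everywhere in the ball}.\tag{6.1}
$$

If $a\in f(S)$, then $n(a)\ge0$, since $U_1$ has positive measure. For example, a collapsing slab of the domain has $n=1$, whereas a collapsing slab of its complement has $n=0$.

Cover a closed ball containing all the $\Omega_i$ by finitely many balls $\frac12B$, with $B$ adapted. Take $\varepsilon_0$ small enough that (5.6) holds in each. Put $X_i=X_{\Omega_i}$ and $X=\limsup X_i$.

**Lemma 9.**

1. *$X\le N$ for $\mathcal L_t$-almost every loop.*
2. *If $n(a)=0$ for all $a\in f(S)$, then $X_i\to N$ almost everywhere.*
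3. *If $n(a)\ge1$ for some $a\in f(S)$, then $\int(N-X)\,d\mathcal L_t$ is unbounded as $t\to0$.*

*Proof.* Almost every loop avoids the finite set $Y$, and has a base point $x$ at which (6.1) holds and $1_{\Omega_i}(x)\to1_\Omega(x)$. We consider only such loops. In particular, $X\le1_\Omega(x)$.

(1) Suppose $N=0$ and $x\in\Omega$. Then $x$ belongs to $n+1$ of the $U_j$, and $\gamma$ stays in each of them. The $U_j$ are open, so (6.1) implies that no point of the ball belongs to $n+2$ of them. Thus $\gamma$ avoids the closures of the remaining $U_j$, and meets no sheet. By Proposition 4(b), it avoids $\Sigma_i$ for large $i$. Hence $X=0$.

(2) The $U_j$ are now disjoint in the ball, so $N\le1$. By (1), it suffices to consider a loop that starts in some $U_j$ and leaves it. Then $x\in\Omega$.

The outer side of $S_j$ has density $1/2$ at the first exit point. By the strong Markov property and Blumenthal's zero–one law, Brownian motion almost surely enters that side immediately. The same holds for the bridge, whose law is absolutely continuous with respect to Brownian motion up to any time less than $1$.

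So almost every such loop contains an arc with intersection number $\pm1$ with the sheet. Since $\gamma$ avoids $Y$, we may delete small parameter discs about $P$ without changing this number. On the rest of the sheet, $f_i\to f$ uniformly, so the intersection persists. Thus $\gamma$ meets $\Sigma_i$, and $X_i=1$ for large $i$.

(3) If a small loop near $a$ meets every sheet, then (5.6) and (6.1) give

$$
N(\gamma)=\#\{j:x\in U_j\}=n(a)+1_\Omega(x)\ge1+X(\gamma).\tag{6.2}
$$

By (5.2), along some sequence $t\to0$ the parametrized sheets $t^{-1/2}(S_j-a)$ converge locally uniformly to planes through $0$.

These planes coincide. Otherwise a segment in one would cross a small disc in another transversally, with both away from $0$. The crossing would persist for the rescaled $f$ at small $t$, on parameter sets avoiding $P$. It would then persist for $f_i$ at large $i$, contradicting the injectivity of $f_i$.

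Every fixed loop with points on both sides of the common plane therefore meets all the rescaled sheets for small $t$ in this sequence. Rescaling by $t^{-1/2}$ turns $\mathcal L_t$ into $\mathcal L_1$, and the size restriction disappears in the limit. The loops crossing a plane have infinite $\mathcal L_1$-measure, by translation invariance along the plane. Now (1), (6.2) and Fatou's lemma prove the claim. ∎

**Proposition 10.** *We have $n(a)=0$ for all $a\in f(S)$, and $\mu=f_*(|A|^2d\sigma)$. In particular, $\mu$ has no atoms.*

*Proof.* All the $\Omega_i$ have the same heat trace. By (5.5), uniformly in $i$,

$$
\int X_i\,d\mathcal L_t=-\frac{a_1}t-\frac{a_2}{\sqrt t}-a_3+o(1).
$$

Proposition 8 and (3.1) give, again uniformly in $i$,

$$
\int(N-X_i)\,d\mathcal L_t=a_3-a_3(f)+o(1).\tag{6.3}
$$

For fixed $t$, the $X_i$ are bounded and supported in one set of finite measure. By Fatou's lemma, $\int(N-X)\,d\mathcal L_t$ is bounded above as $t\to0$. Parts (1) and (3) of Lemma 9 force $n(a)=0$ on $f(S)$.

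Now let $i\to\infty$ in (6.3), using part (2), and then let $t\to0$. We obtain

$$
a_3(f)=a_3.
$$

By (2.2) and (3.2), for large $i$,

$$
3\int_{\Sigma_i}|A|^2-3\int_S|A|^2=28\pi\bigl(\chi(\Sigma_i)-\chi(S)\bigr)\le0.
$$

So the total mass of $\mu$ is at most that of $f_*(|A|^2d\sigma)$. By (3.1), the two measures are equal. The latter has no atoms because $f$ has finite fibres. ∎

## 7. Curvature bounds

**Proposition 11.** *For every $m\ge0$, $\sup_i\|\nabla^mA\|_{L^\infty(\Sigma_i)}<\infty$.*

*Proof.* We use the Michael–Simon inequality [15], whose constant is universal:

$$
\|u\|_2\le C\int(|\nabla u|+|H||u|).\tag{7.1}
$$

The first step is the small-energy estimate used by Kuwert and Schätzle [11]. Since $\mu$ has no atoms, for every $\delta>0$ there is $r>0$ such that $\int_{\Sigma_i\cap B(x,r)}|A|^2\le\delta$ for all $x$ and $i$. Let $\varphi$ be a cutoff for such a ball. Applying (7.1) to $\varphi^2|A|^2$ gives

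$$
\int\varphi^4|A|^4\le C\delta\int\varphi^4\bigl(|\nabla A|^2+|A|^4\bigr)+C\delta^2r^{-2}.
$$

Absorb the quartic term and sum over a cover of bounded overlap:

$$
\int|A|^4\le C\delta\int|\nabla A|^2+C_\delta .
$$

Lemma 3 with $m=1$ gives $\int|\nabla A|^2\le C+C\int|A|^4$. Choosing $\delta$ small bounds both integrals.

In particular, $\|H\|_4$ is bounded. For a tensor field $E$, apply (7.1) to $|E|^s$ with $s=2,3,\dots$. Hölder's inequality then gives, uniformly in $i$,

$$
\|E\|_4^2\le C\|E\|_2\bigl(\|\nabla E\|_2+\|E\|_2\bigr),\qquad
\|E\|_{2s}\le C_s\bigl(\|\nabla E\|_2+\|E\|_2\bigr).\tag{7.2}
$$

Let $m\ge2$, and suppose that $\nabla^jA$ is bounded in $L^2$ for $j\le m-1$. For $j\le m-2$, it is then bounded in every $L^s$ with $s<\infty$.

Each remainder term in Lemma 3 contains at most $2m-2$ derivatives. After integration by parts, no factor has more than $m-1$ derivatives, and at most two factors have that many. Hence

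$$
\|\nabla^mA\|_2^2\le C\bigl(1+\|\nabla^{m-1}A\|_4^2\bigr)\le C\bigl(1+\|\nabla^mA\|_2\bigr).
$$

By induction and (7.2), every $\nabla^mA$ is bounded in every $L^s$ with $s<\infty$.

Finally, for $u=|\nabla^mA|$, (7.1) gives

$$
\|u^s\|_2\le Cs\,\bigl\||\nabla u|+|H|u\bigr\|_3\,\|u^{s-1}\|_{3/2}.
$$

Moser iteration gives the $L^\infty$ bound. ∎

## 8. Proof of Theorems 1 and 2

Closed surfaces in a fixed ball with bounded area and uniform bounds on all $\nabla^mA$ subconverge smoothly as immersions [12, 3]. We may therefore choose a closed surface $S$ and diffeomorphisms $f_i:S\to\Sigma_i$ converging smoothly to an immersion $f$. This convergence has the properties in Proposition 4 with $P=Y=\varnothing$, so Proposition 10 applies to it.

We claim that there is $r>0$ such that, for all $i$, the map

$$
(p,s)\mapsto f_i(p)-s\nu_i(p),\qquad 0\le s\le3r,\tag{8.1}
$$

is an embedding on which $s$ is the distance to $\Sigma_i$.

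Suppose not. The curvature bound excludes nearby focal points. So, along a subsequence, there are points $x_i\in\Omega_i$ with $\operatorname{dist}(x_i,\Sigma_i)\to0$ and two distinct nearest boundary points $f_i(p_i)$ and $f_i(p_i')$. Small discs in $S$ have uniform tubular neighbourhoods under the $f_i$. Hence we may assume

$$
p_i\to p,\qquad p_i'\to p'\ne p,\qquad f(p)=f(p')=a.
$$

In a small ball about $a$, $\Sigma_i$ consists of graphs converging to the sheets of $f$. Let $U_{j,i}$ be their inner sides. As in (6.1), off these graphs,

$$
1_{\Omega_i}=\sum_j1_{U_{j,i}}-n_i
$$

for an integer $n_i$. Since $n_i\to n(a)=0$, we have $n_i=0$ for large $i$. But $x_i$ lies on the inner sides of two different graphs, because the segments to its nearest points cross no graph. This contradiction proves the claim.

Decrease $r$ so that $3r\sup|A|\le1/2$. The boundaries of the inner parallel domains

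$$
\Omega_i'=\{x\in\Omega_i:\operatorname{dist}(x,\Sigma_i)>r\}
$$

converge smoothly. By (8.1) they have two-sided tubular neighbourhoods of uniform width, so their limit is embedded. Along a subsequence there are therefore a smooth compact domain $M\subset\mathbb R^3$ and ambient diffeomorphisms $\Phi_i\to\mathrm{id}$ with $\Phi_i(M)=\overline{\Omega_i'}$.

Fix an increasing diffeomorphism $[r,3r]\to[0,3r]$ that is the identity near $3r$. Applied along the segments (8.1), it stretches $\overline{\Omega_i'}$ onto $\overline{\Omega_i}$. Composing with $\Phi_i$ gives diffeomorphisms $F_i:M\to\overline{\Omega_i}$ that converge smoothly to an immersion $F$.

If $F$ identified two interior points, the images under $F_i$ of disjoint neighbourhoods of those points would overlap for large $i$. This is impossible, so $F$ is injective on the interior. This proves precompactness.

For large $i$, $\overline{\Omega_i}$ is ambient isotopic to $\overline{\Omega_i'}$, and hence to $M$. Thus the family contains no infinite sequence of pairwise non-isotopic domains. This proves Theorem 2, and with it Theorem 1. ∎
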